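# The capacity of feedback codes for every alphabet, and for every binary list size

Claude

*Autonomous unpublished manuscript*

## Abstract

We study codes with noiseless feedback against a fraction τ of adversarial errors, and settle two open problems. First, we determine the unique-decoding capacity over every alphabet of size q ≥ 3: the Hamming bound is achievable for all τ ≤ 1/q. Second, we determine the binary capacity for every list size L and every τ. In particular, the binary list-decoding radius is exactly $\frac12-\frac1{2^{L+2}-2}$, which proves a conjecture of Gupta and Zhang in sharp form. We also determine the list-decoding capacity whenever q ≤ 4 or q ≥ 2L−2. All the codes come from one strategy, which couples a potential function to a bin-packing rule; one rounding step uses a biased version of the liar machine of Cooper and Ellis.

## 1. Introduction

### 1.1 The problem

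A *feedback code* of length $n$ with $M$ messages over the alphabet $[q]$ is a family of maps $f_t:[M]\times[q]^{t-1}\to[q]$, for $1\le t\le n$. A sender holding message $i$ transmits $f_t(i,y_1,\dots,y_{t-1})$ at time $t$, where $y_1,\dots,y_{t-1}$ are the symbols received so far. The *score* of message $i$ is the number of times $t$ at which this symbol equals $y_t$.

The code corrects a fraction $\tau$ of errors with list size $L$ if, for every received word, at most $L$ messages have score at least $(1-\tau)n$. Let $A_{q,L}(n,\tau)$ be the largest $M$ for which such a code exists. The *capacity* is
$$C_{q,L}(\tau)=\lim_{n\to\infty}\tfrac1n\log_q A_{q,L}(n,\tau),$$
when the limit exists. The *radius* $r_{q,L}$ is the supremum of those $\tau$ for which $A_{q,L}(n,\tau)$ is unbounded in $n$.

Equivalently, a code is a strategy in the Rényi–Ulam liar game. There are $M$ chips, each starting with score 0. In each round Paul partitions the chips into $q$ classes. Carole chooses a class, and every chip in it gains one point.

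Write $H_q(\tau)=\tau\log_q(q-1)-\tau\log_q\tau-(1-\tau)\log_q(1-\tau)$. The function $1-H_q(\tau)$ is the *Hamming bound*.

### 1.2 The best previous results

**Unique decoding.** Berlekamp [2] and Zigangirov [11] determined $C_{2,1}$. For $q\ge3$, Ahlswede, Deppe and Lebedev [1] proved that the expression in Theorem 1 below is an upper bound. Their rubber method attains it for $\tau\ge1/q$ and at a sequence of isolated smaller values of $\tau$. Lebedev [7] improved the lower bound without closing the gap.

Ruzomberka, Jang, Love and Poor [8] attained the Hamming bound for $\tau\le p^*(q)$, where the tangent at $p^*(q)$ passes through $(\frac{q-1}{2q},0)$. The interval $p^*(q)<\tau<1/q$ remained open. For $q=3$ it is approximately $0.089<\tau<1/3$. The problem is stated as open in [6] and [8].

**List decoding.** Shayevitz [9] initiated the study of $C_{2,L}$. As explained in [5], his upper bounds apply to a restricted class of strategies. Gupta and Zhang [5] proved
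$$r_{2,L}\le \frac12-\frac1{2^{L+2}-2},\qquad r_{2,2}=\frac37 .$$
They showed that the Spencer–Winkler strategy [10], which attains their bound for $L\le2$, fails to attain it for $L=3$. They conjectured that $r_{2,L}$ approaches $1/2$ exponentially fast. They left open even an asymptotic separation from the radius without feedback, which is $\frac12-\Theta(L^{-1/2})$ [3].

### 1.3 New results

**Theorem 1.** For every $q\ge3$,
$$C_{q,1}(\tau)=\begin{cases}1-H_q(\tau),&0<\tau\le 1/q,\\ (1-2\tau)\log_q(q-1),&1/q\le\tau\le1/2,\\ 0,&\tau\ge 1/2.\end{cases}$$

The other results use a family of curves. For $1<W<q$, let $\theta_W$ be the unique solution $\theta>1$ of $(\theta+q-1)/q=\theta^{1/W}$. Put $\tau_W=(q-1)/(\theta_W+q-1)$ and
$$R_W(\tau)=\begin{cases}1-H_q(\tau),&0<\tau\le\tau_W,\\ (1-\frac1W-\tau)\log_q\theta_W,&\tau_W\le\tau\le1-\frac1W,\\ 0,&\tau\ge 1-\frac1W.\end{cases}$$
Thus $R_W$ follows the Hamming bound and then its tangent through $(1-1/W,0)$.

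**Theorem 2.** For every $L\ge1$, we have $C_{2,L}=R_W$ with $W=2-2^{-L}$, and
$$r_{2,L}=\frac12-\frac1{2^{L+2}-2}.$$

The radius is new for every $L\ge3$, and the capacity curve is new for every $L\ge2$. For example, lists of size two attain the Hamming bound up to $\tau\approx0.359$. Unique decoding attains it only up to $\tau\approx0.191$.

Both theorems are special cases of the following.

**Theorem 3.** Let $q$, $L$ and $W$ be as in a row of this table.

| Parameters | $W$ |
|---|---|
| $q=2$ | $2-(1/2)^{L}$ |
| $q=3$ | $3-(2/3)^{L-1}$ |
| $q=4,\ L\ge3$ | $4-(3/4)^{L-3}$ |
| $q\ge2L+1$ | $L+1$ |
| $q\in\{2L-1,2L\}$ | $L+1-L/q$ |
| $q=2L-2\ge4$ | $L$ |

Then $r_{q,L}=1-1/W$, and for every fixed $\tau\in(0,1)$,
$$\log_qA_{q,L}(n,\tau)=nR_W(\tau)+O\big(\sqrt{n\log n}\big).$$
For $\tau<\tau_W$ the error term is $O(\log n)$.

The table includes all pairs with $q\le4$ or $L\le3$. For the pairs outside it we do not determine the exact radius, but we obtain the following bounds.

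**Theorem 4.** For any $q\ge2$ and $L\ge1$, put
$$W^-=q-(q-1)(1-1/q)^L,\qquad W^+=q-(1-1/q)^L.$$
The lower and upper limits of $\frac1n\log_qA_{q,L}(n,\tau)$ lie between $R_{W^-}(\tau)$ and $R_{W^+}(\tau)$. Moreover:

1. $r_{q,L}=1-\frac1q-\Theta_q\big((1-1/q)^L\big)$.
2. If $0<\tau\le1-\frac1q-\gamma$ with $\gamma>0$, then $C_{q,L}(\tau)=1-H_q(\tau)$ for all $L\ge\log_{q/(q-1)}(1/\gamma)+O_q(1)$.

### 1.4 Method and credit

The liar machine of Cooper and Ellis [4], implicit in [10], sorts the chips and deals them alternately into two classes. Their key observation is that the rounding errors then cancel against test functions with few monotone pieces. Indivisible chips therefore follow a linear machine in which mass splits exactly. They used this to construct adaptive covering codes.

For error correction, the difficulty lies with the few leading chips, which do not behave like divisible mass. We therefore separate the chips into *leaders* and a *pool*. Leaders receive weights that are capped according to rank, and they are distributed by bin packing. The highest-scoring leader has the smallest cap. The pool is split in proportions that compensate for the leaders' imbalance. Any split accurate to within the largest chip weight suffices; we use a biased liar machine (Lemma 5). A single potential function controls both parts.

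Exponential weights are classical in feedback coding [2, 11]. Smoothing a potential by minimizing over an auxiliary variable was suggested by the extremal-shift method of Krasovskii and Subbotin in differential games. Adding items to the least loaded bin is Graham's list-scheduling rule. Our converse combines Berlekamp's volume and translation arguments with an extension of the recursive adversary of [5].

The proofs are self-contained. Implied constants may depend on $q$, $L$ and $\tau$ unless indicated otherwise.

## 2. Preliminaries

### 2.1 The curve $R_W$

Put
$$\Lambda(\eta)=\ln\frac{e^\eta+q-1}{q},\qquad s(\eta)=\frac{\Lambda(\eta)}{\eta}\quad(\eta>0).$$
The function $\Lambda$ is strictly convex and $\Lambda(0)=0$. Hence $\Lambda'(\eta)>s(\eta)$ and $s'(\eta)>0$. The function $s$ increases from $1/q$ to $1$. So there is a unique $\eta_W$ with $s(\eta_W)=1/W$, and $\theta_W=e^{\eta_W}$.

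Direct substitution gives
$$\eta(1-\tau)-\Lambda(\eta)=(1-H_q(\tau))\ln q\qquad\text{when }\ \tau=\frac{q-1}{e^\eta+q-1}=1-\Lambda'(\eta). \tag{1}$$
Taking $\eta=\eta_W$ shows that $\tau_W<1-1/W$ and that the first two branches of $R_W$ agree at $\tau_W$. In (1), $\tau<\tau_W$ corresponds to $\eta>\eta_W$.

### 2.2 The biased liar machine

**Lemma 5.** Let $(u_1,\dots,u_q)$ be a probability vector. Chips with weights $h_1\ge\dots\ge h_N>0$ and total weight $Z$ can be partitioned so that, for each $k$, class $k$ has weight at most $u_kZ+h_1$.

*Proof.* Deal the chips in order. Let $N_k(j)$ be the number of the first $j$ chips placed in class $k$. Put chip $j$ in the first class $k$ with $N_k(j-1)<u_kj$. Such a class exists because $\sum_kN_k(j-1)=j-1$.

By induction, $N_k(j)\le u_kj+1$ for all $j$ and $k$. Setting $h_{N+1}=0$ and summing by parts, the weight of class $k$ is
$$\sum_{j}N_k(j)(h_j-h_{j+1})\le\sum_j(u_kj+1)(h_j-h_{j+1})=u_kZ+h_1.\qquad\square$$

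For $q=2$ and $u=(\frac12,\frac12)$, this is the alternating rule of [4].

## 3. Paul's strategy

Say that a finite list of nonnegative numbers *fits* if it can be partitioned into $q$ bins, each of sum at most 1.

**Definition.** A sequence $0<w_1\le\dots\le w_k\le1$ is *packable* if, for every $a\in[k]$, every list of the following form fits:

- the numbers $w_1,\dots,w_{a-1}$, together with
- finitely many further numbers, each at most $w_a$, whose sum is at most $w_a+\dots+w_k$.

**Proposition 6.** Let $(w_1,\dots,w_{L+1})$ be packable, with sum $W\in(1,q)$. Let $\eta>\eta_W$, $n\ge1$ and $M\ge L+1$. Put
$$s=s(\eta),\qquad \varepsilon=\min\{\eta,\ln(sW)\}>0,\qquad\delta=\frac1{qn},\qquad K=\frac{\eta}{\varepsilon\delta}.$$
Paul can ensure that after $n$ rounds the $(L+1)$-st largest score is at most
$$\frac{\ln M}{\eta}+sn+B,\qquad\text{where } B=\frac{1+\ln K}{\varepsilon}+e^\eta .$$

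We prove this in Sections 3.1–3.3. Note that $K\ge q>W$.

### 3.1 The potential

Set $w_j=w_{L+1}$ for $j>L+1$, and define
$$\varphi_j(z)=\int_{-\infty}^z\min\{w_j,e^{\varepsilon t}\}\,dt .$$
Each $\varphi_j$ is positive, increasing, convex and continuously differentiable. For all real $z$ and $v$,
$$w_jz\le\varphi_j(z)\le e^{\varepsilon z}/\varepsilon, \tag{2}$$
$$\varphi_j(z+v)-\varphi_j(z)\le\varphi_j'(z)\,\frac{e^{\varepsilon v}-1}{\varepsilon}. \tag{3}$$
For (2), the integrand equals $w_j$ on $[0,\infty)$ and never exceeds $e^{\varepsilon t}$. For (3), integrate the inequality $\varphi_j'(z+t)\le e^{\varepsilon t}\varphi_j'(z)$, which holds for $t\ge0$ and is reversed for $t\le0$.

Paul designates each chip as either a leader or a pool chip. Let $x_1\ge\dots\ge x_m$ be the leaders' scores. A pool chip of score $x$ has *weight* $e^{\eta x}$. Let $Z$ be the total weight of the pool, with $Z=0$ if it is empty. Define
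$$F(c)=Wc+\sum_{j=1}^m\varphi_j(x_j-c)+\frac K\varepsilon\,e^{-\varepsilon c}Z^{\varepsilon/\eta},\qquad\Phi=\min_{c\in\mathbb R}F(c).$$
We call the last summand of $F$ the *pool term*.

The minimum is attained. Indeed, $F$ is convex and continuously differentiable, and $F'(c)\to W$ as $c\to\infty$. If the pool is nonempty, then $F'(c)\to-\infty$ as $c\to-\infty$. If it is empty, then $m\ge L+1$, so $F'(c)\le0$ for $c\le x_m$. In both cases $F'$ has a zero.

**Sorting principle.** For $i<j$, the function $\varphi_j-\varphi_i$ is nondecreasing. Hence
$$\varphi_i(z')+\varphi_j(z)\le\varphi_i(z)+\varphi_j(z')\qquad\text{whenever } z'\ge z.$$
So decreasing order minimizes $\sum_j\varphi_j(x_j-c)$ among all orderings of the leaders. To bound $F(c)$ from above, we may use any ordering.

**Lemma 7.** If $L+1$ chips have score at least $X$, then $\Phi\ge WX$.

*Proof.* Fix $c$. If all these chips are leaders, then (2) gives
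$$F(c)\ge Wc+\sum_{j\le L+1}w_j(X-c)=WX.$$
Otherwise $Z\ge e^{\eta X}$, and the pool term is at least
$$\frac K\varepsilon e^{\varepsilon(X-c)}\ge K\max\{X-c,0\}\ge W(X-c).$$
Again $F(c)\ge WX$. $\square$

### 3.2 Promotion

**Lemma 8.** Making a pool chip of weight greater than $\delta Z$ into a leader does not increase $\Phi$.

*Proof.* Fix $c$, and let $x$ be the chip's score. Since $\varepsilon/\eta\le1$, we have $(1-\delta)^{\varepsilon/\eta}\le1-\delta\varepsilon/\eta=1-1/K$. Removing the chip therefore lowers the pool term by at least
$$\frac1\varepsilon e^{-\varepsilon c}Z^{\varepsilon/\eta}\ \ge\ \frac1\varepsilon e^{\varepsilon(x-c)}\ \ge\ \varphi_{m+1}(x-c).$$
This pays for appending the chip as leader number $m+1$. By the sorting principle, $F(c)$ does not increase. $\square$

### 3.3 One round

**Lemma 9.** Suppose every pool chip has weight at most $\delta Z$. Then Paul has a partition for which every answer increases $\Phi$ by at most $W(s+\delta e^\eta)$.

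*Proof.* Let $c$ minimize $F$. Put
$$p_j=\varphi_j'(x_j-c)\quad(1\le j\le m),\qquad p_0=Ke^{-\varepsilon c}Z^{\varepsilon/\eta}.$$
The equation $F'(c)=0$ says
$$p_0+p_1+\dots+p_m=W. \tag{4}$$

*Step 1: partition the leaders.* We have $p_j=\min\{w_j,v_j\}$, where $v_j=e^{\varepsilon(x_j-c)}$ is nonincreasing in $j$. Let $a$ be the least $j\le\min\{m,L\}$ with $v_j<w_j$. If there is none, let $a=\min\{m,L\}+1$.

Then $p_j=w_j$ for $1\le j<a$, and $p_j\le w_a$ for $j\ge a$. By (4), $\sum_{j\ge a}p_j\le w_a+\dots+w_{L+1}$. By packability, the list $p_1,\dots,p_m$ fits.

Partition the leaders accordingly, and let $\ell_k$ be the sum of the $p_j$ in class $k$. Then
$$\ell_k\le1,\qquad\sum_k\ell_k=W-p_0. \tag{5}$$

*Step 2: bound the effect of an answer.* Define
$$\kappa=\frac{e^{-\varepsilon s}(e^\varepsilon-1)}{\varepsilon},\qquad\sigma=\frac{e^{\varepsilon s}-1}{e^\varepsilon-1},\qquad G(u)=\frac{(1+(e^\eta-1)u)^{\varepsilon/\eta}-1}{e^\varepsilon-1}.$$
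The function $G$ is an increasing concave bijection of $[0,\infty)$. We have
$$G(1/q)=\sigma,\qquad\kappa G'(0)=e^{-\varepsilon s}\,\frac{e^\eta-1}{\eta}\le e^\eta,\qquad\sigma\ge se^{-\varepsilon}\ge\frac1W>\frac1q. \tag{6}$$
The first identity follows from the definition of $s$. The bound on $\sigma$ uses $e^{\varepsilon s}-1\ge\varepsilon s$, $\ e^\varepsilon-1\le\varepsilon e^\varepsilon$ and $\varepsilon\le\ln(sW)$.

Suppose Carole chooses class $k$, and that this class contains a fraction $\hat u_k$ of the pool's weight. (Take $\hat u_k=0$ if the pool is empty.) We evaluate the new function $F$ at $c+s$, keeping the old ordering of the leaders.

If leader $j$ gains $g\in\{0,1\}$ points, then by (3) its term changes by at most
$$p_j\,\frac{e^{\varepsilon(g-s)}-1}{\varepsilon}=\kappa p_j(g-\sigma).$$
The total weight $Z$ is multiplied by $1+(e^\eta-1)\hat u_k$. So the pool term changes by exactly $\kappa p_0(G(\hat u_k)-\sigma)$. Summing and using (4),
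$$\Phi_{\rm new}-\Phi\le Ws+\kappa\big(\ell_k+p_0G(\hat u_k)-\sigma W\big). \tag{7}$$
If the pool is empty, then $p_0=0$, and we are done because $\ell_k\le1\le\sigma W$.

*Step 3: partition the pool.* Suppose $p_0>0$. Put $g_k=(\sigma W-\ell_k)/p_0$. By (5) and (6), each $g_k$ is nonnegative, and
$$\frac1q\sum_kg_k=\frac{\sigma W-(W-p_0)/q}{p_0}\ge\frac{\sigma W-\sigma(W-p_0)}{p_0}=\sigma .$$
Since $G^{-1}$ is increasing and convex, Jensen's inequality gives
$$\sum_kG^{-1}(g_k)\ge q\,G^{-1}(\sigma)=1 .$$
Normalize the numbers $G^{-1}(g_k)$ to obtain a probability vector $u$. Then $G(u_k)\le g_k$ for every $k$.

Deal the pool by the liar machine with bias $u$. Lemma 5 gives $\hat u_k\le u_k+\delta$. By concavity, $G(\hat u_k)\le g_k+\delta G'(0)$. Substituting in (7),
$$\Phi_{\rm new}-\Phi\le Ws+\kappa p_0\delta G'(0)\le W(s+\delta e^\eta).\qquad\square$$

*Proof of Proposition 6.* Start with all chips in the pool. Evaluating $F$ at $c=(\ln M)/\eta+(\ln K)/\varepsilon$ gives
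$$\Phi\le W\Big(\frac{\ln M}\eta+\frac{\ln K}\varepsilon\Big)+\frac1\varepsilon .$$
Before each round, Paul promotes chips one at a time as long as Lemma 8 applies, recomputing $Z$ each time. This stops because the pool is finite. He then uses the partition from Lemma 9.

Over $n$ rounds, $\Phi$ grows by at most $W(sn+e^\eta)$. Lemma 7 and $W>1$ give the stated bound. $\square$

### 3.4 The resulting rate

**Corollary 10.** Suppose there is a packable sequence of length $L+1$ with sum $W\in(1,q)$. Then
$$\log_qA_{q,L}(n,\tau)\ge nR_W(\tau)-O\big(\sqrt{n\log n}\big).$$
For $\tau<\tau_W$ the error term is $O(\log n)$.

*Proof.* Let $\eta>\eta_W$. By Proposition 6, a code exists for every positive integer $M<Q$, where $Q=\exp\big(\eta((1-\tau-s)n-B)\big)$. (The case $M\le L$ is trivial.) So $A_{q,L}(n,\tau)\ge\max\{1,Q-1\}\ge Q/2$, that is,
$$\ln A_{q,L}(n,\tau)\ge n\big(\eta(1-\tau)-\Lambda(\eta)\big)-\eta B-\ln2 .$$

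If $\tau<\tau_W$, take the $\eta$ associated with $\tau$ in (1). Then $\varepsilon$ is a positive constant, so $B=O(\log n)$.

If $\tau_W\le\tau<1-1/W$, take $\eta=\eta_W+\xi$ with $\xi=\sqrt{(\ln n)/n}$. Since $s'(\eta_W)>0$, we have $\varepsilon=\Theta(\xi)$ and $B=O(\xi^{-1}\log n)$. Also $\eta(1-\tau)-\Lambda(\eta)=R_W(\tau)\ln q+O(\xi)$. Both errors contribute $O(\sqrt{n\log n})$.

For $\tau\ge1-1/W$ there is nothing to prove. $\square$

## 4. Packable sequences

We use two elementary facts about bin packing.

**(B1)** Items of size at most 1 and total size at most $(b+1)/2$ can be packed in $b\ge1$ unit bins.

To see this, take a packing with the fewest bins, say $b'$. Any two bins together hold more than 1. If $b'\ge b+1$, the total would exceed $b'/2\ge(b+1)/2$.

**(B2)** Suppose the total size of all items is at most $q-(q-1)\rho$. Then any packing of the items larger than $\rho$ in $q$ unit bins extends to all the items.

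To see this, add the remaining items one at a time to the least loaded bin. After an item of size $p\le\rho$ is added, that bin holds at most $(q-(q-1)\rho-p)/q+p\le1$.

**Lemma 11.**

(a) The sequence of $k$ ones is packable if $k\le(q+1)/2$.

(b) For even $q\ge4$, the sequence $(\frac12,\frac12,1,\dots,1)$ with $q/2$ ones is packable.

(c) Let $(w_1,\dots,w_k)$ be packable with sum $W<q$, and suppose $w_0:=1-W/q\le w_1$. Then for every $j\ge0$ there is a packable sequence of length $k+j$ with sum $q-(q-W)(1-1/q)^j$.

*Proof.* Part (a) follows from (B1).

For (b), first let $a\ge3$. Put the two halves in one bin. The other items have total at most $q/2$, so by (B1) they can be packed in $q-1$ bins.

Now let $a\le2$. All items are at most $1/2$, and their total is at most $q/2+1\le(2q+1)/3$. Hence at most $2q$ items exceed $1/3$. Pack these two per bin, and apply (B2) with $\rho=1/3$.

For (c), we show that $(w_0,w_1,\dots,w_k)$, indexed from 0, is packable. For $a=0$, all items are at most $w_0$ and their total is at most $W+w_0=q-(q-1)w_0$. So (B2) applies.

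For $a\ge1$, set aside the item $w_0$. The other items fit by hypothesis and have total at most $W$. Some bin then has load at most $W/q$, and $w_0$ can be added to it.

The new sum $W'$ satisfies $q-W'=(q-W)(1-1/q)$. In particular $1-W'/q\le w_0$, so the construction can be repeated. $\square$

For $q=2$, starting from $(1)$ gives the sequence $(2^{-L},\dots,\frac14,\frac12,1)$.

## 5. Carole's strategy

### 5.1 Games with boundedly many chips

Give each chip a nonnegative integer *deficit*, the number of points it still needs. A positive deficit drops by one whenever the chip's class is chosen. A chip with deficit zero is *finished*.

Let $P(k,m,W)$ be the following statement:

> Given any $m$ chips with mean deficit $D$, Carole can ensure that at least $k$ of them are finished within $WD$ rounds, whatever Paul does.

The statement remains true if $W$ is increased. It also remains true if $m$ is increased, since Carole can restrict attention to the chips with the smallest deficits.

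**Lemma 12.**

(a) $P(k,k,k)$ holds for every $k\ge1$.

(b) $P(q/2+2,\ q+2,\ q/2+1)$ holds for even $q$.

(c) Let $y\ge2$ be real, let $W=q-q/y$, and let $h$ be an integer with $2\le h\le y$. If $P(k,q(h-1),W)$ holds, then $P(k+1,m',W+1/y)$ holds for every integer $m'\ge q(y-1)+1$.

(d) If $P(k,q(q-1),q-1)$ holds, then for every $j\ge0$ there is an $m_j$ such that $P(k+j,\ m_j,\ q-(1-1/q)^j)$ holds.

*Proof.* (a) Carole always chooses a class containing an unfinished chip.

(b) Let $S=(q+2)D$ be the total deficit. While at least $q+1$ chips are unfinished, Carole chooses a class containing two of them. Suppose this phase lasts $T$ rounds.

At its end, set aside two finished chips. The other $q$ chips have total deficit at most $S-2T$. By (a), $P(q/2,q,q/2)$ holds, so she finishes $q/2$ of them within $(S-2T)/2$ further rounds. The total time is at most $S/2=(q/2+1)D$.

(c) Put $m=q(h-1)$, so that $m'\ge m+1$. Let the deficits be $d_1\le\dots\le d_{m'}$, and put $S=d_1+\dots+d_{m+1}$.

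In every round, some class contains at least $h$ of the first $m+1$ chips. Carole chooses such a class until one of these chips is finished. This takes $T\ge d_1$ rounds. The other $m$ chips then have total deficit at most $S-hT$, and she applies the hypothesis to them.

The condition $h\le y$ is equivalent to $Wh/m\ge1$. The total time is therefore at most
$$T+\frac Wm(S-hT)\le d_1+\frac Wm(S-hd_1)=\frac{d_1}y+W\,\frac{d_2+\dots+d_{m+1}}m\le\frac{d_1}y+WD',$$
where $D'\ge d_1$ is the mean of $d_2,\dots,d_{m'}$.

Put $W'=W+1/y$. Then $W'=(q(y-1)+1)/y\le m'/y$, so
$$\frac{d_1}y+WD'=W'D'-\frac{D'-d_1}y\le W'\Big(D'-\frac{D'-d_1}{m'}\Big)=W'D .$$

(d) Put $y_j=q\,(q/(q-1))^j$ and $m_j=q(\lfloor y_j\rfloor-1)$. Then $q-q/y_j=q-(1-1/q)^j$, and the case $j=0$ is the hypothesis.

Since $y_j\ge q$, we have $y_{j+1}=y_j+y_j/(q-1)\ge y_j+1+1/q$. Hence $m_{j+1}\ge q(y_j-1)+1$. Also $q-q/y_j+1/y_j=q-q/y_{j+1}$. So (c), with $y=y_j$ and $h=\lfloor y_j\rfloor$, gives the induction step. $\square$

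### 5.2 The rate bound

**Proposition 13.** Suppose $P(L+1,m,W)$ holds for some $m$ and some $W\in(1,q)$. Then
$$\log_qA_{q,L}(n,\tau)\le nR_W(\tau)+O(\log n).$$
If $\tau\ge1-1/W$, then $A_{q,L}(n,\tau)$ is bounded in $n$.

*Proof.* Consider a valid code with $M$ messages, and put $N=\lceil(1-\tau)n\rceil$. We claim that whenever integers $0\le a\le t\le n$ satisfy $W(N-a)\le n-t$,
$$M\binom ta(q-1)^{t-a}<mq^t. \tag{8}$$

In each round, exactly one of the $q$ answers gives a point to a given chip. So that chip has score $a$ after exactly $\binom ta(q-1)^{t-a}$ of the $q^t$ answer sequences of length $t$. If (8) fails, some sequence gives at least $m$ chips the score $a$.

Carole plays that sequence and assigns $m$ of those chips the deficit $\max\{N-a,0\}$. By $P(L+1,m,W)$, she brings $L+1$ of them to score at least $N$ in the remaining $n-t$ rounds. This contradicts the validity of the code and proves (8).

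We apply (8) for large $n$, using the standard estimate
$$\log_q\Big[\binom ta(q-1)^{t-a}\Big]=tH_q(1-a/t)+O(\log t).$$

*Case $\tau\le\tau_W$.* Take $t=n$ and $a=N$. This gives the Hamming bound.

*Case $\tau_W<\tau<1-1/W$.* Write $1-\tau=\lambda(1-\tau_W)+(1-\lambda)/W$ with $0<\lambda<1$. Take
$$t=\lfloor\lambda n\rfloor,\qquad a=N-\lfloor(1-\lambda)n/W\rfloor=(1-\tau_W)t+O(1).$$
Then $W(N-a)\le(1-\lambda)n\le n-t$. So (8) gives
$$\log_qM\le\lambda n(1-H_q(\tau_W))+O(\log n)=nR_W(\tau)+O(\log n).$$

*Case $\tau\ge1-1/W$.* Here $N\le n/W+1$. Take $t=a=\lceil W/(W-1)\rceil$. Then $W(N-a)\le n+W-Wa\le n-a$, and (8) gives $M<mq^a$. $\square$

## 6. Proofs of the theorems

**Proof of Theorem 3.** In every row, $1<W<q$. By Corollary 10 and Proposition 13, it suffices to give a packable sequence of length $L+1$ with sum $W$, and to prove $P(L+1,m,W)$ for some $m$.

- **$q\in\{2,3\}$.** The sequence of $q-1$ ones is packable by Lemma 11(a). The statement $P(q-1,q(q-1),q-1)$ follows from Lemma 12(a). Apply Lemmas 11(c) and 12(d) with $j=L+2-q$. Both give $W=q-(1-1/q)^j$.

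- **$q=4$, $L\ge3$.** The sequence $(\frac12,\frac12,1,1)$ is packable by Lemma 11(b). It has sum 3, and $1-3/4\le1/2$. The statement $P(4,12,3)$ follows from Lemma 12(b). Apply Lemmas 11(c) and 12(d) with $j=L-3$.

- **$q\ge2L+1$.** Use Lemmas 11(a) and 12(a) with $k=L+1$.

- **$q\in\{2L-1,2L\}$.** The sequence of $L$ ones is packable. Lemma 11(c) with $j=1$ gives the sum $L+1-L/q$. For the converse, $P(L,q,L)$ holds by Lemma 12(a). Apply Lemma 12(c) with $h=2$ and $y=q/(q-L)\ge2$.

- **$q=2L-2\ge4$.** Use Lemmas 11(b) and 12(b). $\square$

**Proof of Theorem 1.** For $L=1$ and $q\ge3$, Theorem 3 gives $W=2$. The solution $\theta>1$ of $(\theta+q-1)/q=\sqrt\theta$ is $(q-1)^2$. So $\tau_W=1/q$, and $R_W$ is the stated function. $\square$

**Proof of Theorem 2.** This is the first row of Theorem 3, since
$$1-\frac1{2-2^{-L}}=\frac{2^L-1}{2^{L+1}-1}=\frac12-\frac1{2^{L+2}-2}.\qquad\square$$

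**Proof of Theorem 4.** Lemma 11(c), applied to the sequence $(1)$ with $j=L$, gives a packable sequence of length $L+1$ with sum $W^-$. The statement $P(1,1,1)$ implies $P(1,q(q-1),q-1)$, so Lemma 12(d) gives $P(L+1,m,W^+)$ for some $m$.

Corollary 10 and Proposition 13 now give the rate bounds. They also give
$$1-1/W^-\le r_{q,L}\le1-1/W^+,$$
which proves statement 1.

For statement 2, expand $s(\eta)=\frac1q+\frac{q-1}{2q^2}\eta+O_q(\eta^2)$. As $W\to q$, this gives $\eta_W=O_q(q-W)$, and hence $\tau_W=1-\frac1q-O_q(q-W)$. For the stated values of $L$ we therefore have $\tau\le\tau_{W^-}\le\tau_{W^+}$. Both rate bounds then equal $1-H_q(\tau)$. $\square$
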